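\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{setup}[thm]{Set-Up}
\newtheorem*{convention*}{Convention}

\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\divi}{div}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
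\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\pD}{{}^{p}\!D}

\begin{document}

\title{A Lefschetz theorem for multiplier ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

A singular hermitian metric $h=e^{-\varphi}$ on a line bundle determines a
closed subset $Z$ of the underlying manifold $X$, the locus where
$e^{-\varphi}$ fails to be locally integrable. Integrability conditions of this
kind describe the bottom of the Hodge filtration. Schnell and Yang \cite{SY}
prove that the lowest Hodge piece of a pure Hodge module consists exactly of the
$L^2$ sections. If $X$ is projective and $h$ is a metric on $-K_X$ with strictly
positive curvature, Nadel's theorem \cite{Nadel} implies that $X$ and the
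subscheme defined by the multiplier ideal $\cI(h)$ have the same cohomology with
coefficients in the structure sheaf. In particular $Z$ is connected. The
algebraic form of this fact is the connectedness theorem of Koll\'ar and
Shokurov \cite{Shokurov}, \cite[Theorem 17.4]{FA}, which is a basic tool in
birational geometry.

One would like to know whether such positivity also controls the rest of the
topology of $Z$. The difficulty is that $Z$ can have bad singularities and
components of different dimensions, and that nothing is known about the number
of its equations. So the usual Lefschetz theorems do not apply. We show that a
Lefschetz theorem nevertheless holds, with coefficients in any Hodge module, in
a range that depends only on the amount of positivity.

Let $f:X\to S$ be a projective morphism of normal quasi-projective varieties
with $f_*\cO_X=\cO_S$, and let $n=\dim X$. Let $D$ be an effective $\QQ$-divisor
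such that $K_X+D$ is $\QQ$-Cartier, and let $\Nklt(X,D)$ be the locus where the
pair is not klt. We call a nonempty closed subset $Z\subset X$
\emph{admissible} if it contains $\Nklt(X,D)$ and each of its irreducible
components is the center of a divisor with log discrepancy at most $1$. The main
example is $\Nklt(X,D)$ itself, when it is nonempty.

\begin{mainthm}\label{thm:main}
Let $H$ be an $f$-ample Cartier divisor and $r\geq 0$ an integer such that
\[ -(K_X+D+rH) \quad \text{is $f$-nef and $f$-big.} \]
Let $Z$ be admissible, and assume that $U=X\setminus Z$ is $\QQ$-factorial. Put
$q=n-r$.
\begin{enumerate}
\item For every $s\in f(Z)$ and every perverse sheaf $\cK$ on $U$, the fiber
$U_s=U\cap f^{-1}(s)$ satisfies
\[ H^i_c(U_s,\cK|_{U_s})=0 \quad \text{for } i<-q. \]
\item If $S$ is a point, then $H^i(U,\cF)=0$ for $i>q$ and every quasi-coherent
sheaf $\cF$ on $U$.
\end{enumerate}
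If $Z=\Nklt(X,D)$ and $H$ is $f$-generated, then both statements hold with
$q=n-r-1$.
\end{mainthm}

Both values of $q$ are optimal (see \S\ref{sec:examples}). When $U$ is smooth,
we can apply (1) to constant sheaves over all prime fields, and we get a higher
connectedness theorem: for every fiber $X_s$ that meets $Z$, however singular,
\begin{equation}\label{eqn:connected}
H^i(X_s,Z_s;\ZZ)=0 \quad \text{for } i<n-q.
\end{equation}
In the language of metrics, the theorem has the following form.

\begin{maincor}\label{cor:metric}
Let $X$ be a projective manifold of dimension $n$, let $H$ be an ample divisor,
and let $r\geq0$ be an integer. Let $h$ be a singular hermitian metric on
$-K_X-rH$ whose curvature dominates a K\"ahler form, and assume that the zero
locus $Z$ of $\cI(h)$ is nonempty. Put $q=n-r$, or $q=n-r-1$ if $H$ is globally
generated.
\begin{enumerate}
\item For every mixed Hodge module $\cM$ on $X$, the restriction map
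\[ H^i(X,\cM)\to H^i(Z,\cM|_Z) \]
is bijective for $i<-q-1$ and injective for $i=-q-1$.
\item The variety $X\setminus Z$ has coherent cohomological dimension at most
$q$, and the local cohomology sheaves $\cH^i_Z(\cO_X)$ vanish for $i>q+1$.
\item If $Y$ is a smooth compactification of $X\setminus Z$ by a simple normal
crossing divisor $E$, then
\[ H^b\bigl(Y,\Omega^a_Y(\log E)(-E)\bigr)=0 \quad \text{for } a+b<n-q. \]
\item If $n-q\geq4$, then $X$ and the subscheme defined by $\cI(h)$ have the
same Picard group.
\end{enumerate}
\end{maincor}

For instance, take a hypersurface of degree $d$ in $\PP^n$ and a rational number
$c>0$. If the set of points where the log canonical threshold is at most $c$ is
nonempty, then its complement has cohomological dimension less than
$\lfloor cd\rfloor$, whatever $n$ is. Theorem~\ref{thm:main} also gives a
theorem of Barth type on every Fano manifold.

\begin{maincor}\label{cor:fano}
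Let $X$ be a projective manifold with $-K_X\sim \iota H$, where $H$ is ample and
$\iota$ is a positive integer. Let $\emptyset\neq Z\subsetneq X$ be the common
zero locus of any number of sections of $\cO_X(dH)$. If all components of $Z$
have codimension at most $e$, then $H^i(X,Z;\ZZ)=0$ for $i<\iota-1-d(e-1)$.
\end{maincor}

Barth's theorem \cite{Barth} concerns submanifolds of $\PP^n$. It was extended to
other homogeneous spaces by Sommese \cite{Sommese}, and the arguments depend on
positivity of the ambient tangent bundle. For singular subvarieties, the work of
Ogus \cite{Ogus}, Faltings \cite{Faltings} and Lyubeznik \cite{Lyubeznik} gives
a range like Barth's in terms of local invariants such as the number of local
equations, and a range of about $n/e$ in terms of the codimension $e$ alone. In
Theorem~\ref{thm:main} no positivity of the tangent bundle is needed, and the
local bound is part of the conclusion. The use of $e$ and $d$ to produce a
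singular divisor, as in Corollary~\ref{cor:fano}, goes back to Bertram, Ein and
Lazarsfeld \cite{BEL}. Beltrametti, H\"oring and Novelli \cite{BHN} show that
the index of a Fano variety bounds the dimension of its non-klt locus from
below.

Here is an outline of the proof. We first modify $X$ along $Z$ so that $Z$
becomes the support of an effective divisor $P$, and then we run a minimal model
program for $-P$. Programs of this kind have been used to study connectedness
and dual complexes \cite{KX,Birkar,FS}. At each step, the complement of $P$ is
affine over the target of the contraction, and it changes only by losing the
exceptional locus. Artin's and Serre's vanishing theorems then bound the change
in cohomology by the dimension of the flipped locus, or of the image of the
contracted divisor. The main point is that this locus is small whenever the step
affects $U$. The reason is that the transform of $H$ has base points along it,
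while the pair stays klt with $r$ copies of $H$ in the boundary. We turn this
into a bound on the codimension by a local version of the Hilbert polynomial
argument of Kobayashi and Ochiai \cite{KO}.

The results that we quote are collected in \S\ref{sec:prelim}. The proofs and
some examples are in \S\ref{sec:proofs}.

\begin{convention*}
Varieties are irreducible and defined over $\mathbb{C}$. Quasi-coherent sheaves
are algebraic. Constructible complexes have coefficients in an arbitrary field,
and the constant sheaf on a smooth $n$-fold is perverse when placed in degree
$-n$.
\end{convention*}

\section{Preliminaries}\label{sec:prelim}

\subsection{Pairs}\label{sec:pairs}
We follow the terminology of \cite{KM}. For a prime divisor $v$ over $X$, we
write $A_{X,D}(v)$ for its log discrepancy, and $A_X(v)$ if $D=0$. We write
$v(G)$ for the coefficient of $v$ in the pullback of a $\QQ$-Cartier divisor
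$G$. The locus $\Nklt(X,D)$ is the union of the centers of all $v$ with
$A_{X,D}(v)\leq0$. We use three standard facts.
\begin{enumerate}
\item (Negativity lemma, \cite[Lemma 3.39]{KM}.) Let $\pi:Y\to X$ be a proper
birational morphism of normal varieties. If $-G$ is $\pi$-nef and $\pi_*G\geq0$,
then $G\geq0$.
\item Let $\pi$ be a projective morphism with connected fibers. If $G\geq0$ and
$-G$ is $\pi$-nef, then every fiber that meets $\Supp G$ is contained in it.
Indeed, otherwise some curve in that fiber would have positive intersection with
$G$.
\item (Relative Kawamata--Viehweg vanishing, \cite[Theorem 1-2-3]{KMM}.) Let
$\pi:W\to T$ be projective, with $W$ smooth. If the $\QQ$-divisor $Q$ is
$\pi$-nef and $\pi$-big, and its fractional part has simple normal crossing
support, then $R^i\pi_*\cO_W(K_W+\lceil Q\rceil)=0$ for $i>0$.
\end{enumerate}
For a birational morphism, every divisor is relatively big.

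\subsection{The minimal model program}\label{sec:mmp}
We need the following result of Birkar, Cascini, Hacon and McKernan
\cite[Corollaries 1.3.3 and 1.4.2]{BCHM}.

\begin{thm}\label{thm:BCHM}
Let $(Y,B)$ be a $\QQ$-factorial klt pair, projective over a quasi-projective
variety $S$, with $B$ big over $S$. Then there is a finite sequence
\[ Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_\ell \]
of divisorial contractions and flips for $K_Y+B$ over $S$, such that either
$K_{Y_\ell}+B_\ell$ is nef over $S$, or there is a Mori fiber space
$Y_\ell\to T_\ell$ for $K_{Y_\ell}+B_\ell$ over $S$.
\end{thm}

Here and below, $G_i$ denotes the pushforward to $Y_i$ of a divisor $G$ on $Y$.
Each $(Y_i,B_i)$ is $\QQ$-factorial and klt, and log discrepancies do not
decrease along the sequence \cite[Lemma 3.38]{KM}. We write the $i$-th step as
\[ Y_i\xrightarrow{\ \phi_i\ }T_i\xleftarrow{\ \psi_i\ }Y_{i+1}. \]
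The morphism $\phi_i$ contracts an extremal ray $R_i$, and $\psi_i$ is the
identity if $\phi_i$ is divisorial. Put
\[ C_i=\phi_i(\Exc\phi_i), \qquad \Sigma_i=\psi_i^{-1}(C_i). \]
Thus $\Sigma_i\subset Y_{i+1}$ is the flipped locus or the image of the
contracted divisor, and
$Y_i\setminus\Exc\phi_i\cong Y_{i+1}\setminus\Sigma_i$. By the contraction
theorem, a $\QQ$-divisor of degree zero on $R_i$ is $\QQ$-linearly equivalent to
a pullback from $T_i$. The same holds for the ray $R_\ell$ of a Mori fiber
space.

\begin{lemma}\label{lem:contains}
If $G\geq0$ and $G_i\cdot R_i>0$, then $\Sigma_i\subset\Supp G_{i+1}$.
\end{lemma}

\begin{proof}
Suppose that $\phi_i$ is divisorial. Some component of $G_i$ is positive on
$R_i$. It is not the exceptional divisor, which is negative on $R_i$, and it
meets every fiber of positive dimension. So its image is a component of
$G_{i+1}$ containing $\Sigma_i$.

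Suppose that the step is a flip. Choose $c>0$ such that $G_i+c(K_{Y_i}+B_i)$ has
degree zero on $R_i$. This divisor comes from $T_i$, and $K_{Y_{i+1}}+B_{i+1}$
is $\psi_i$-ample. Hence $G_{i+1}$ is negative on every curve contracted by
$\psi_i$. These curves cover $\Sigma_i$.
\end{proof}

\subsection{Divisors through a log canonical point}
The next lemma is \cite[Theorem 18.22]{FA}. It is needed only for the last
sentence of Theorem~\ref{thm:main}. We recall the proof, since our divisors may
be reducible.

\begin{lemma}\label{lem:count}
Let $Y$ be a normal variety with $K_Y$ $\QQ$-Cartier. Let $G^1,\dots,G^m$ be
effective $\QQ$-Cartier divisors with integer coefficients, all containing a
subvariety $\Sigma$ of codimension $c$. If $b_j\geq0$ and $(Y,\sum b_jG^j)$ is
log canonical, then $\sum b_j\leq c$.
\end{lemma}

\begin{proof}
After cutting by general hyperplanes and shrinking, we may assume that $\Sigma$
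is a point $y$ and that $\dim Y=c$. After taking cyclic covers that are \'etale
in codimension one, we may assume that each $G^j$ is defined by an element of
the maximal ideal $\mathfrak m_y$. Both operations preserve log canonicity
\cite[Lemma 5.17 and Proposition 5.20]{KM}.

Let $x_1,\dots,x_c$ generate a reduction of $\mathfrak m_y$, and let $v$ be a
prime divisor over $y$ on the normalized blowup of this ideal. It dominates the
exceptional divisor of the blowup of $0\in\mathbb{A}^c$, with ramification index
$e=v(\mathfrak m_y)$. So the form $dx_1\wedge\cdots\wedge dx_c$ vanishes to
order $ce-1$ along $v$. Its divisor on $Y$ is effective, and therefore
$A_Y(v)\leq ce$. On the other hand,
$A_Y(v)\geq\sum b_j\,v(G^j)\geq e\sum b_j$.
\end{proof}

\subsection{Perverse sheaves}\label{sec:perverse}
For an algebraic set $V$, let $\pD^{\geq0}(V)$ be the category of constructible
complexes with perverse cohomology in degrees $\geq0$. Let $D^{\geq k}(V)$ be
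the category of those with ordinary cohomology sheaves in degrees $\geq k$. We
use the following facts from \cite{BBD}.
\begin{enumerate}
\item $\pD^{\geq0}(V)\subset D^{\geq-\dim V}(V)$.
\item Restriction to an open subset preserves $\pD^{\geq0}$, and so does
$\kappa^!$ for a closed embedding $\kappa$.
\item (Artin vanishing, \cite[Corollaire 4.1.2]{BBD}.) If $g$ is an affine
morphism, then $Rg_!$ preserves $\pD^{\geq0}$.
\end{enumerate}

\subsection{Singular hermitian metrics}
Let $h=e^{-\varphi}$ be a singular hermitian metric on a line bundle $L$ over a
projective manifold $X$. The multiplier ideal $\cI(h)=\cI(\varphi)$ consists of
the holomorphic functions $g$ for which $|g|^2e^{-\varphi}$ is locally
integrable. If the curvature of $h$ dominates a K\"ahler form, then $\cI(h)$ is
coherent and $H^i(X,\omega_X\otimes L\otimes\cI(h))=0$ for $i>0$ \cite{Nadel}.
The following lemma is a form of the equisingular approximation of \cite{DPS}.

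\begin{lemma}\label{lem:approx}
If the curvature of $h$ dominates a K\"ahler form, then there is an effective
$\QQ$-divisor $D$ such that $L-D$ is ample and $\Nklt(X,D)$ is the zero locus
$Z$ of $\cI(h)$.
\end{lemma}

\begin{proof}
Fix a very ample divisor $A$ and a small rational number $\delta>0$. Let $m$ be
large and divisible, and put $\fa=\cI(m\varphi)$. By Nadel vanishing and
Castelnuovo--Mumford regularity, $\cO_X(m(L-\delta A))\otimes\fa$ is globally
generated. Let $D$ be $\frac1{m-1}$ times the divisor of a general section. Then
$L-D\sim_\QQ(m\delta A-L)/(m-1)$ is ample. By
\cite[Proposition 9.2.26]{Laz}, $\Nklt(X,D)$ is the locus where
$|\fa|^{-2/(m-1)}$ is not locally integrable. Here $|\fa|^2$ is the sum of the
squared absolute values of local generators of $\fa$.

This locus contains $Z$, by H\"older's inequality applied to
\[ e^{-\varphi}=\bigl(|\fa|^2e^{-m\varphi}\bigr)^{1/m}
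   \bigl(|\fa|^{-2/(m-1)}\bigr)^{(m-1)/m}. \]
Conversely, the Ohsawa--Takegoshi theorem gives $|\fa|^2\geq c\,e^{m\varphi}$
locally, for some $c>0$ \cite[Proposition 3.1]{Demailly}. So $\Nklt(X,D)$ lies
in the zero locus of $\cI(\frac m{m-1}\varphi)$. These zero loci decrease as $m$
grows, hence they stabilize. By the openness theorem \cite{Berndtsson,GZ}, their
intersection is $Z$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Corollaries \ref{cor:metric} and \ref{cor:fano}}
We first deduce the two corollaries from Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:metric}]
Lemma~\ref{lem:approx} gives $D\geq0$ such that $-(K_X+D+rH)$ is ample and
$Z=\Nklt(X,D)$. So Theorem~\ref{thm:main} applies, with $S$ a point.

Assertion (1) follows from the long exact sequence relating the cohomology of
$X$ and $Z$ to the compactly supported cohomology of $U$, for the perverse sheaf
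underlying $\cM$. The first half of (2) is Theorem~\ref{thm:main}(2). If
$V\subset X$ is an affine open subset, then $V\cap U\to U$ is an affine
morphism, so $H^i(V\cap U,\cO)=0$ for $i>q$. This gives the second half. The
group in (3) is $\operatorname{gr}_F^aH^{a+b}_c(U,\mathbb{C})$, which vanishes
by \eqref{eqn:connected}.

For (4), give $Z$ the scheme structure defined by $\cI(h)$. Multiplying $h$ by a
smooth semi-positive metric on $rH$ and using Nadel vanishing, we get
$H^i(X,\cI(h))=0$ for $i>0$. Thus $H^i(X,\cO_X)\cong H^i(Z,\cO_Z)$ for $i=1,2$.
By \eqref{eqn:connected}, we also have $H^i(X,\ZZ)\cong H^i(Z,\ZZ)$ for $i=1,2$.
We conclude by comparing the two exponential sequences.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fano}]
Put $r=\iota-1-d(e-1)$. We may assume that $r\geq0$. Take $m\geq e$ general
members of $|dH|$ containing $Z$, and let $D$ be $(e-1)/m$ times their sum. By
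Bertini's theorem, $(X,D)$ is klt outside $Z$. Blowing up the generic point of a
component of $Z$ gives a divisor of log discrepancy at most $e-(e-1)=1$. So $Z$
is admissible. Since $-(K_X+D+rH)\sim_\QQ H$, the assertion follows from
\eqref{eqn:connected}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}: first half}\label{sec:first}
In this half we construct a decreasing chain of open subsets of $U$. By the
\emph{general case} we mean the assertion with $q=n-r$, and by the \emph{special
case} the last sentence of the theorem, with $q=n-r-1$.

The statement is local on $S$, so we assume that $S$ is affine. By Kodaira's
lemma, there is an effective $\QQ$-Cartier divisor $G$ such that
$-(K_X+D+\epsilon G+rH)$ is ample for all small rational $\epsilon>0$. After
adding to $G$ a small multiple of a Cartier divisor containing $Z$, we may
assume that $Z\subset\Supp G$. For small $\epsilon$, the pair
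$(X,D+\epsilon G)$ is still klt on $U$. Replacing $D$ by $D+\epsilon G$ strictly
lowers the log discrepancy of every divisor centered in $Z$. We can therefore
work in the following situation.

\begin{setup}\label{setup}
The variety $S$ is affine, and there are rational numbers $t>r$ and $0<a\leq1$
with the following properties.
\begin{itemize}
\item The divisor $-(K_X+D+tH)$ is ample, and $(X,D)$ is klt on $U$.
\item Each component of $Z$ is the center of a divisor $v$ with $A_{X,D}(v)<a$.
We fix one such $v$ for each component.
\item In the general case $a=1$. In the special case $a<t-r$.
\end{itemize}
\end{setup}

\textbf{Step 1}. We construct a projective birational morphism $\pi:Y\to X$ that
is an isomorphism over $U$, a $\QQ$-factorial klt pair $(Y,\Gamma)$, and an
effective $\QQ$-divisor $P$, such that
\begin{equation}\label{eqn:model}
K_Y+\Gamma=\pi^*(K_X+D)-P, \qquad \Supp P=\pi^{-1}(Z),
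\end{equation}
and such that every component of $P$ has coefficient $1-a$ in $\Gamma$.

Let $p:X'\to X$ be a log resolution of $(X,D)$ and $Z$ on which the fixed
divisors appear. Let $\mathcal E$ be the set of prime divisors $v\subset X'$
with $p(v)\subset Z$ and $A_{X,D}(v)<a$. Every other prime divisor on $X'$ has
positive log discrepancy. Define a boundary $\Gamma'$ on $X'$ by the following
coefficients:
\begin{itemize}
\item $1-a$, if $v\in\mathcal E$;
\item a rational number in $[0,1)$ larger than $1-A_{X,D}(v)$, if
$v\notin\mathcal E$ is exceptional;
\item the coefficient of $v$ in $D$, in all other cases.
\end{itemize}
Then $(X',\Gamma')$ is klt, and
\[ K_{X'}+\Gamma'=p^*(K_X+D)+Q'-P'. \]
Here $P'$ is effective and its components are exactly the elements of
$\mathcal E$, while $Q'$ is effective and its components are exactly the
exceptional divisors outside $\mathcal E$.

Apply Theorem~\ref{thm:BCHM} over $X$. Since $p$ is birational, we get a model
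$\pi:(Y,\Gamma)\to X$ on which the pushforward $Q-P$ of $Q'-P'$ is $\pi$-nef.
The negativity lemma gives $P-Q\geq0$, hence $Q=0$. Thus $\pi$ has no
exceptional divisor over $U$. As $U$ is $\QQ$-factorial, $\pi$ is an isomorphism
over $U$. For $v\in\mathcal E$ we have
\[ A_{X,D}(v)+v(P)=A_{Y,\Gamma}(v)\geq A_{X',\Gamma'}(v)=a>A_{X,D}(v), \]
so the center of $v$ on $Y$ lies in $\Supp P$. This shows that
$\pi(\Supp P)=Z$. Since $-P$ is $\pi$-nef, \S\ref{sec:pairs}(2) gives
$\Supp P=\pi^{-1}(Z)$.

\textbf{Step 2}. We run a minimal model program for $-P$. Let $m>t$ be large. In
the general case, let $\Theta$ be $t/m$ times a general member of $|mH|$. In the
special case, let
\[ \Theta=\tfrac tm\,(H^1+\cdots+H^m) \]
with general $H^j\in|H|$. Let $\Lambda\sim_\QQ-(K_X+D+tH)$ be a small multiple
of a general very ample divisor. We use the same letters for the pullbacks of
$H,H^j,\Theta,\Lambda$ to $Y$, and put $B=\Gamma+\Theta+\Lambda$. By Bertini's
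theorem, $(Y,B)$ is klt. Moreover, $B$ is big over $S$, and by
\eqref{eqn:model},
\[ K_Y+B\sim_\QQ-P. \]
Apply Theorem~\ref{thm:BCHM} to $(Y,B)$ over $S$, with the notation of
\S\ref{sec:mmp}. Every ray $R_i$ that occurs satisfies $P_i\cdot R_i>0$.

\textbf{Step 3}. Put $U_i=Y_i\setminus\Supp P_i$. Lemma~\ref{lem:contains} gives
\begin{equation}\label{eqn:inP}
\Sigma_i\subset\Supp P_{i+1}.
\end{equation}
Hence $U_{i+1}=U_i\setminus\Exc\phi_i$, and we obtain a chain of open subsets
\[ U=U_0\supset U_1\supset\cdots\supset U_\ell. \]
It also follows from \eqref{eqn:inP} that
$\psi_i(\Supp P_{i+1})\supset\phi_i(\Supp P_i)$. So the image of $\Supp P_\ell$
in $S$ contains $f(Z)$.

The effective divisor $P_i$ is ample over $T_i$, and $P_{i+1}$ is
$\QQ$-Cartier. Therefore the two morphisms
\begin{equation}\label{eqn:affine}
g_i:U_i\to T_i, \qquad j_i:U_{i+1}\hookrightarrow Y_{i+1}
\end{equation}
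are affine. If the program ends with a Mori fiber space, then
$g_\ell:U_\ell\to T_\ell$ is affine for the same reason.

\subsection{The modified loci are small}
The following estimate is the heart of the proof.

\begin{prop}\label{prop:small}
In the situation of \S\ref{sec:first}, the following hold.
\begin{enumerate}
\item If $i<\ell$ and $U_{i+1}\neq U_i$, then $\dim\Sigma_i\leq q-1$.
\item If the program ends with a Mori fiber space, then $\dim T_\ell\leq q$.
\end{enumerate}
\end{prop}

We begin with a lemma that does not involve the minimal model program.

\begin{lemma}\label{lem:hilbert}
Let $V$ be a $\QQ$-factorial variety, let $w:W\to V$ be a projective resolution
whose exceptional locus is a simple normal crossing divisor, and let $L$ be a
$w$-nef Cartier divisor on $W$. Put
\[ L_V=w_*L, \qquad N=w^*L_V-L. \]
Let $r\geq0$ be an integer such that $A_V(v)>r\cdot v(N)$ for every prime
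divisor $v\subset W$.
\begin{enumerate}
\item Every component of $w(\Supp N)$ has codimension at least $r+1$ in $V$.
\item Let $V\to T$ be projective and surjective, with $\dim T<\dim V$. Assume
that $L$ is nef over $T$, and that $L_V$ and $-(K_V+rL_V)$ are ample over $T$.
Then $\dim V-\dim T\geq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The divisor $N$ is exceptional, and it is effective by the negativity lemma. For
a rational number $\lambda$, put $G_\lambda=\lceil K_{W/V}-\lambda N\rceil$. By
assumption, $G_r$ is effective and exceptional. For every integer $k$ we have
\begin{equation}\label{eqn:adjoint}
G_\lambda-kL=K_W+\bigl\lceil-w^*(K_V+\lambda L_V)+(\lambda-k)L\bigr\rceil.
\end{equation}
If a rational function $g$ is a section of $\cO_W(G_r-kL)$ over an open subset
of $V$, then on that subset
\begin{equation}\label{eqn:section}
\divi_V(g)-kL_V\geq0,
\end{equation}
because $G_r$ is exceptional.

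(1) Let $\eta$ be the generic point of a component of $w(\Supp N)$ of
codimension $c$. We localize $V$ at $\eta$. Then $N\neq0$, and all components of
$N$ lie over $\eta$. Let $\lambda>r$ be the minimum of $A_V(v)/v(N)$ over these
components. The coefficients of $G_\lambda$ are at least $-1$ along the
components of $N$, with equality for one of them, and they are nonnegative
elsewhere. The divisor $F=G_r-G_\lambda$ is effective and supported on $N$. So
$F$ is a scheme of dimension $c-1$, projective over an Artinian quotient of
$\cO_{V,\eta}$. Measuring cohomology by its length, we see that
\[ \chi(k)=\chi\bigl(F,\cO_F(G_r-kL)\bigr) \]
is a polynomial in $k$ of degree at most $c-1$.

Let $0\leq k\leq r$. By \eqref{eqn:adjoint} and \S\ref{sec:pairs}(3), the
sheaves $\cO_W(G_r-kL)$ and $\cO_W(G_\lambda-kL)$ have no higher direct images
under $w$. Hence
\[ \chi(k)=\operatorname{length}\,
   \bigl(w_*\cO_W(G_r-kL)\big/w_*\cO_W(G_\lambda-kL)\bigr). \]
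The constant function $1$ shows that $\chi(0)\neq0$. Now let $1\leq k\leq r$,
and let $g$ be a section of $w_*\cO_W(G_r-kL)$. Pulling back
\eqref{eqn:section} gives $\divi_W(g)-kL\geq kN$. The left side has integer
coefficients, so
\[ \divi_W(g)-kL\geq\lceil kN\rceil\geq-G_\lambda. \]
Thus $\chi(k)=0$. The nonzero polynomial $\chi$ therefore has $r$ distinct
roots, and $r\leq c-1$.

(2) Let $W_\xi$ be the generic fiber of $W\to T$. The function
$\chi(k)=\chi(W_\xi,\cO(G_r-kL))$ is a polynomial of degree at most
$\dim V-\dim T$. For $0\leq k\leq r$, it equals $h^0(W_\xi,\cO(G_r-kL))$, again
by \eqref{eqn:adjoint} and \S\ref{sec:pairs}(3). This number is nonzero for
$k=0$. It is zero for $1\leq k\leq r$ by \eqref{eqn:section}, since $L_V$ is
ample on the generic fiber of $V\to T$, which has positive dimension. We
conclude as before.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
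Let $i$ be as in (1), or let $i=\ell$ in (2). In either case, some curve $C$
with class in $R_i$ meets $U_i$. Since $U_i$ is an open subset of $X$ and $H$ is
ample, a member of some $|kH|$ passes through a point of $C\cap U_i$ without
containing $C\cap U_i$. Pulling it back to $Y$ and pushing it forward to $Y_i$,
we find that
\begin{equation}\label{eqn:positive}
H_i\cdot R_i>0.
\end{equation}
Put $V=Y_{i+1}$ in (1) and $V=Y_\ell$ in (2), and indicate pushforwards from $Y$
to $V$ by a subscript $V$.

\textbf{The general case}. Choose a resolution $w:W\to V$ as in
Lemma~\ref{lem:hilbert} that also dominates $Y$. Let $L$ and $\Theta_W$ be the
pullbacks of $H$ and $\Theta$ to $W$. Then $L$ is nef over $S$. The map
$Y\dashrightarrow V$ extracts no divisor, so $L_V=H_V$ and
$w_*\Theta_W=\Theta_V$. Since $\Theta_W-tL$ is a rational multiple of a
principal divisor, we get
\[ w^*\Theta_V=\Theta_W+tN\geq rN. \]
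The pair $(V,\Theta_V)$ is klt, because $\Theta_V\leq B_V$. Hence
$A_V(v)>r\cdot v(N)$ for every prime divisor $v\subset W$, and
Lemma~\ref{lem:hilbert} applies.

For (1), it is enough to show that $\Sigma_i\subset w(\Supp N)$. Let $y$ be a
point of $V$ outside $w(\Supp N)$. The fiber $w^{-1}(y)$ is connected and
projective, and $L$ is numerically trivial on it. So it maps to a single point
$x\in X$. Choose $k>0$ and a member $M\in|kH|$ that avoids $x$. Then $M_V$
avoids $y$. But $M_V$ contains $\Sigma_i$, by \eqref{eqn:positive} and
Lemma~\ref{lem:contains}. Thus $y\notin\Sigma_i$.

For (2), note that every effective divisor on $V$ is nonnegative on $R_\ell$,
since the curves in this ray cover $V$. It follows that
\begin{equation}\label{eqn:fano}
-(K_V+B') \text{ is ample over } T_\ell \text{ whenever } 0\leq B'\leq B_V.
\end{equation}
Taking $B'=(r/t)\Theta_V$, we see that $-(K_V+rH_V)$ is ample over $T_\ell$. So
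is $H_V$, by \eqref{eqn:positive}. Lemma~\ref{lem:hilbert}(2) gives
$\dim T_\ell\leq n-r$.

\textbf{The special case}. For a component $E$ of $P_V$, consider the boundary
\[ B'=(1-a)E+\tfrac tm\,(H^1_V+\cdots+H^m_V)\leq B_V. \]
The pair $(V,B')$ is klt, and the $m+1$ displayed coefficients add up to
$t+1-a>r+1$.

For (1), let $\Sigma$ be an irreducible component of $\Sigma_i$. By
\eqref{eqn:inP}, we can choose $E$ to contain $\Sigma$. Each $H^j_V$ contains
$\Sigma$ as well, by \eqref{eqn:positive} and Lemma~\ref{lem:contains}.
Lemma~\ref{lem:count} shows that $\Sigma$ has codimension at least $r+2$.

For (2), choose $E$ with $E\cdot R_\ell>0$, and let $F$ be a general fiber of
$V\to T_\ell$. The pair $(F,B'|_F)$ is klt. Up to $\QQ$-linear equivalence,
every divisor on $V$ restricts to a rational multiple of one ample Cartier
divisor $A$ on $F$. This multiple is positive for $E$ and for each $H^j_V$, and
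it is negative for $K_V+B'$ by \eqref{eqn:fano}. Consider the cone
\[ \widehat F=\Spec\bigoplus_{k\geq0}H^0(F,\cO_F(kA)). \]
By \cite[Lemma 3.1 and Proposition 3.14]{Kollar}, its canonical divisor and the
cones over $E|_F$ and $H^j_V|_F$ are $\QQ$-Cartier, and the cone over
$(F,B'|_F)$ is klt. Lemma~\ref{lem:count}, applied at the vertex, gives
$\dim F+1>r+1$. Hence $\dim T_\ell\leq n-r-1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}: second half}
We prove both assertions for $U_i$ in place of $U$, by descending induction on
$i$.

\textbf{Step 1}. We start with perverse sheaves. Let $f_i:U_i\to S$ be the
restriction of $f$, and put $\cK_i=R(f_i)_!(\cK|_{U_i})$. By base change, we
have to show that
\begin{equation}\label{eqn:stalk}
\cH^k(\cK_i)_s=0 \quad \text{for } k<-q \text{ and } s\in f(Z).
\end{equation}

Let $i=\ell$. Suppose first that $-P_\ell$ is nef over $S$. The fibers of
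$Y_\ell\to S$ are connected, because $Y_\ell$ is normal and birational to $X$
over $S$. The fiber over $s$ meets $\Supp P_\ell$, so it is contained in
$\Supp P_\ell$ by \S\ref{sec:pairs}(2). Then $f_\ell^{-1}(s)$ is empty and
\eqref{eqn:stalk} holds. Otherwise the program ends with a Mori fiber space. By
Artin vanishing and Proposition~\ref{prop:small}(2),
\[ R(g_\ell)_!(\cK|_{U_\ell})\in\pD^{\geq0}(T_\ell)\subset D^{\geq-q}(T_\ell). \]
Pushing forward to $S$ gives \eqref{eqn:stalk}.

Now let $i<\ell$, and assume \eqref{eqn:stalk} for $i+1$. We may assume that
$U_{i+1}\neq U_i$. Put $\sigma=\dim\Sigma_i$, so that $\sigma\leq q-1$ by
Proposition~\ref{prop:small}(1). By \eqref{eqn:affine} and Artin vanishing, the
complexes
\[ \cG=R(g_i)_!(\cK|_{U_i}) \quad\text{and}\quad
   \cG'=(j_i)_!(\cK|_{U_{i+1}}) \]
lie in $\pD^{\geq0}(T_i)$ and $\pD^{\geq0}(Y_{i+1})$. The inclusion
$U_{i+1}\subset U_i$ gives a distinguished triangle
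\[ R(\psi_i)_*\cG'\to\cG\to\cC\xrightarrow{+1} \]
on $T_i$, in which $\cC$ is supported on $C_i$. Let
$\kappa:C_i\hookrightarrow T_i$ and $\kappa':\Sigma_i\hookrightarrow Y_{i+1}$ be
the inclusions. As $\dim C_i\leq\sigma$, both $\kappa^!\cG$ and
$\kappa'^!\cG'$ lie in $D^{\geq-\sigma}$, by \S\ref{sec:perverse}. Hence so does
\[ \kappa^!R(\psi_i)_*\cG'\cong R(\psi_i|_{\Sigma_i})_*\,\kappa'^!\cG'. \]
It follows that $\cC=\kappa_*\kappa^!\cC$ lies in
$D^{\geq-\sigma-1}(T_i)\subset D^{\geq-q}(T_i)$. Pushing the triangle forward
along the proper morphism $T_i\to S$, we see that the cone of
$\cK_{i+1}\to\cK_i$ lies in $D^{\geq-q}(S)$. This proves \eqref{eqn:stalk} for
$i$.

\textbf{Step 2}. We turn to quasi-coherent sheaves, so $S$ is a point. Since
$P_\ell$ is effective and nonzero, $-P_\ell$ is not nef, and the program ends
with a Mori fiber space. The morphism $g_\ell$ is affine and
$\dim T_\ell\leq q$. Hence quasi-coherent sheaves on $U_\ell$ have no cohomology
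above degree $q$.

Let $i<\ell$, assume the same for $U_{i+1}$, and suppose again that
$U_{i+1}\neq U_i$. Let $\cF$ be quasi-coherent on $U_i$, and put
$\cF'=(j_i)_*(\cF|_{U_{i+1}})$. Complete the restriction morphism to a
distinguished triangle
\[ (g_i)_*\cF\to R(\psi_i)_*\cF'\to\cC\xrightarrow{+1}. \]
Because $g_i$ and $j_i$ are affine, it gives exact sequences
\begin{equation}\label{eqn:les}
H^{k-1}(T_i,\cC)\to H^k(U_i,\cF)\to H^k(U_{i+1},\cF).
\end{equation}
All cohomology sheaves of $\cC$ are supported on $C_i$, which has dimension at
most $\sigma=\dim\Sigma_i$. For $b\geq1$ we have
$\cH^b(\cC)=R^b(\psi_i)_*\cF'$. Write $\cF'$ as the union of its coherent
subsheaves and apply the theorem on formal functions. This shows that
$\cH^b(\cC)$ is supported on the closed set where the fibers of $\psi_i$ have
dimension at least $b$. These fibers lie in $\Sigma_i$, so that set has
dimension at most $\sigma-b$. By Grothendieck's vanishing theorem and the
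hypercohomology spectral sequence, $H^{k-1}(T_i,\cC)=0$ for $k-1>\sigma$. Since
$\sigma\leq q-1$, both outer terms of \eqref{eqn:les} vanish for $k>q$. This
completes the proof of Theorem~\ref{thm:main}. \qed

\subsection{Examples}\label{sec:examples}
In the examples, $S$ is a point, $X=\PP^n$, and $H$ is a hyperplane.

\begin{ex}
Both values of $q$ are attained. Let $1\leq r\leq n-1$, and let $Z$ be a linear
subspace of dimension $r-1$ or $r$. Let $D$ be $n-r$ times the average of many
general hyperplanes containing $Z$. Then $(X,D)$ is klt outside $Z$, and
$-(K_X+D+rH)\sim_\QQ H$.

If $\dim Z=r-1$, the blowup of $Z$ has log discrepancy $1$, so $Z$ is
admissible. If $\dim Z=r$, then $Z=\Nklt(X,D)$. In each case $U$ contains a
linear subspace $\PP^q$, where $q=n-r$ and $q=n-r-1$ respectively. The canonical
sheaf of this subspace has cohomology in degree $q$, and the perverse sheaf
$\QQ_{\PP^q}[q]$ has cohomology in degree $-q$.
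\end{ex}

\begin{ex}
Both conditions in the definition of an admissible set are needed. Let $n\geq4$
and let $Z$ be a point, so that $U$ has cohomological dimension $n-1$. With
$D=0$ and $r=n$, only the condition on the components of $Z$ fails. With $D$
equal to twice a hyperplane through $Z$ and $r=n-2$, only the condition
$Z\supset\Nklt(X,D)$ fails. In both cases $n-1>n-r$.
\end{ex}

\begin{remark}
We do not know whether global generation of $H$ is needed in the last sentence
of Theorem~\ref{thm:main}. For constant coefficients and $Z=\Nklt(X,D)$, the
range in \eqref{eqn:connected} may also be one short of the truth. When $r=0$,
the Koll\'ar--Shokurov theorem gives the vanishing in degree $r+1$ as well, and
our argument does not recover this.
\end{remark}

\end{document}
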